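\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\del}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\KS}{\operatorname{KS}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Derivations and incompressibility of congruence covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Fakhruddin and Saini on the
$p$-incompressibility of congruence covers of unitary Shimura
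varieties. It rests on one elementary inequality for derivations of
$p$-adically valued fields, and it needs no hypothesis on the signature
or on the splitting of $p$. The same inequality proves Brosnan's
conjecture that multiplication by $p$ on an abelian variety in
characteristic zero is $p$-incompressible.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Fix a prime $p$ and a field $K$ of characteristic zero. A dominant
generically finite morphism $X\to Y$ of integral $K$-varieties is
called \emph{incompressible} if it is not birational to the pullback of
a cover of a variety of smaller dimension. It is
\emph{$p$-incompressible} if this remains true after every generically
finite base change of degree prime to $p$. In terms of $L=K(Y)$ and
$M=K(X)$, the failure of $p$-incompressibility means that there are a
finite extension $L_1/L$, a field $L'$ with $K\subset L'\subset L_1$,
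and a finite $L'$-algebra $B$ such that
\begin{equation}\label{e:comp}
 p\nmid [L_1:L],\qquad \trdeg_K L'<\dim Y,\qquad
 M\otimes_L L_1\cong B\otimes_{L'}L_1,
\end{equation}
the last as $L_1$-algebras.

Farb, Kisin and Wolfson \cite{FKW} proved $p$-incompressibility of the
principal level $p$ cover for many Shimura varieties whose reduction at
$p$ has ordinary points. Fakhruddin and Saini \cite[Theorem 5.1]{FS}
went beyond the ordinary case. Their theorem concerns unitary groups in
$2\delta+1$ variables over a CM field $F$ which at each real place are
either definite or of signature $(\delta,\delta+1)$, and odd primes of
good reduction that split completely in the maximal totally real
subfield of $F$. Other cases have been obtained from toroidal
compactifications and from prismatic cohomology \cite{BF,FKW2,Chen};
those methods need a boundary or a large prime. Our aim is to give a
simple proof of the theorem of Fakhruddin and Saini. The proof yields
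the following more general result, stated precisely as
Theorem~\ref{t:main}.

\begin{thm}\label{t:intro}
Let $S$ be a PEL Shimura variety of type A or C, and let $p$ be an odd
prime at which the PEL datum is unramified and the level is
hyperspecial. Then the principal level $p$ cover $S(p)\to S$ is
$p$-incompressible on every component.
\end{thm}

The paper \cite{FS} also proves cases of a conjecture of Brosnan
\cite[Conjecture 6.1]{FS}. That conjecture was established for large
$p$ in \cite{FKW2}, and Koll\'ar and Zhuang \cite{KZ} proved
incompressibility, though not $p$-incompressibility, for all $p$. Our
method gives the full statement with little extra work.

\begin{thm}\label{t:ab}
Let $A$ be an abelian variety over a field of characteristic zero. Then
$[p]:A\to A$ is $p$-incompressible for every prime $p$.
\end{thm}

The proof in \cite{FS} constructs an action of a noncommutative finite
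flat group scheme on an integral model of $S(p)$ and studies its
possible stabilizers. It draws on Wedhorn's density theorem, Moonen's
theory of $\mu$-ordinary $p$-divisible groups and the work of Caraiani
and Scholze on Igusa varieties. We use none of this. A compression
provides a vector field tangent to its fibres, which we scale to be
integral and nonzero along the special fibre of the smooth model of
$S$. Normalize valuations by $v(p)=1$. We show that the lift of this
vector field to $S(p)$ has a pole of order less than $1/(p-1)$. On the
other hand, its Kodaira--Spencer class forces a pole of order greater
than $1-1/(p-1)$. For odd $p$ this is a contradiction. Both estimates
come from Lemma~\ref{l:key}.

Several ingredients have precedents. From \cite{FKW} we take the ideas
of working at a generic point of the special fibre, of handling $L_1/L$
by tame ramification, and of using Kummer theory. The non-strict form
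of Lemma~\ref{l:key} is the comparison between the norm and the
spectral norm of a derivation that is familiar from $p$-adic
differential equations (cf.\ \cite[Chapter 6]{Ked}). Lemma~\ref{l:ht}
is a version of Fargues's bound for the cokernel of the Hodge--Tate map
\cite{Far}, and Lemma~\ref{l:hor} expresses the classical fact that
$d\log$ classes are horizontal. We prove all three lemmas directly.

In \S\ref{s:der} we attach a derivation to a compression. In
\S\ref{s:ks} we estimate Kodaira--Spencer classes and deduce a
criterion for incompressibility. We check its hypotheses for PEL
Shimura varieties in \S\ref{s:shim} and conclude in \S\ref{s:ed}.
Theorem~\ref{t:ab} is proved in \S\ref{s:ab}, using only \S\ref{s:der}.

\subsection{Notation}

All valued fields have characteristic $0$ and residue characteristic
$p$; residue fields need not be perfect. Valuations are denoted by $v$
and normalized by $v(p)=1$. We put
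\[
 \ve=\frac{1}{p-1}.
\]
The valuation ring of a valued field $N$ is $O_N$. For an element $x$
of a finite free $O_N$-module, $v(x)$ is the least valuation of its
coordinates in any basis. The letter $R$ denotes a dvr with fraction
field $K$. Derivations are only assumed to be $\Z$-linear, unless a
base ring is named.

A \emph{lattice} in a discretely valued field $N$ is an additive
subgroup $\Lambda$ with $p^aO_N\subset\Lambda\subset p^{-a}O_N$ for
some integer $a\ge0$. If $O_N$ is finite over the valuation ring
$O_{N_1}$ of a subfield, then the $O_{N_1}$-span of any basis of
$N/N_1$ is a lattice.

\section{Derivations and essential dimension}\label{s:der}

\subsection{Derivations preserving a lattice}

The following lemma is the source of all our estimates.

\begin{lem}\label{l:key}
Let $\del$ be a derivation of a discretely valued field $N$. If $\del$
preserves a lattice, then $v(\del f)>-\ve$ for all $f\in O_N$.
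\end{lem}

\begin{proof}
With $a$ as in the definition of a lattice, we have
$\del^n(O_N)\subset p^{-2a}O_N$ for all $n$. We use the identity
\begin{equation}\label{e:symbol}
 n!\,(\del f)^n=\sum_{j=0}^n\binom nj(-f)^{n-j}\,\del^n(f^j).
\end{equation}
To prove it, extend $\del$ to $N[t]$ by $\del t=0$. The Leibniz rule
gives $\del^n((f-t)^n)\equiv n!\,(\del f)^n$ modulo $f-t$; now expand
$(f-t)^n$ and set $t=f$.

For $f\in O_N$, \eqref{e:symbol} gives $v(n!)+n\,v(\del f)\ge-2a$. Take
$n=p^m-1$ with $m>2a$. By Legendre's formula $v(n!)=n\ve-m$, so
$n\,(v(\del f)+\ve)\ge m-2a>0$.
\end{proof}

\subsection{The derivation attached to a compression}

Let $\mc Y$ be an integral smooth $R$-scheme with generic fibre $Y$ and
function field $L$. Let $\eta$ be a generic point of its special fibre.
We give $L$ the valuation with ring $O_L=\mc O_{\mc Y,\eta}$. By
smoothness, a uniformizer $\pi$ of $R$ is also one of $O_L$.

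\begin{prop}\label{p:der}
Let $M/L$ be a finite extension, equipped with any extension of $v$.
Suppose that $M/L$ is not $p$-incompressible. Then there are a
discretely valued extension $N$ of the valued field $M$, containing the
$p$-th roots of unity, and a $K$-derivation $\del$ of $N$ such that
\begin{enumerate}
\item $\min_{f\in O_L}v(\del f)=0$;
\item $v(\del f)>-\ve$ for all $f\in O_N$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L_1$, $L'$ and $B$ be as in \eqref{e:comp}, and let $\widehat L$
be the completion of $L$. The algebra $L_1\otimes_L\widehat L$ is a
product of fields, and one of them, say $N_1$, has degree prime to $p$
over $\widehat L$. Its ramification index $e$ and its residue degree
are prime to $p$, so it is tamely ramified. Hence
\[
 O_{N_1}=O'[\varpi],\qquad \varpi^e=u\pi,
\]
where $O'$ is finite \'etale over $O_{\widehat L}$ and $u$ is a unit of
$O'$.

Let $n=\dim Y$. Choose $x_1,\dots,x_n\in O_L$ whose differentials form
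a basis of $\Omega_{O_L/R}$, and let $\del_1,\dots,\del_n$ be the dual
derivations. Each $\del_i$ extends to $O_{\widehat L}$ by continuity,
to $O'$ by \'etaleness, and then to $N_1$. It preserves $O_{N_1}$,
because $\del_i\varpi=\varpi\,\del_iu/(eu)$.

Let $t_1,\dots,t_r$ be a transcendence basis of $L'/K$. As $r<n$, the
linear equations $\sum_i a_i\,\del_it_j=0$, $1\le j\le r$, have a
nonzero solution in $N_1^n$. Scale it so that $\min_i v(a_i)=0$, and
put $\del=\sum_i a_i\del_i$. Then $\del$ preserves $O_{N_1}$ and
$\del x_i=a_i$, which gives (1). The unique extension of $\del$ to an
algebraic closure $\overline N_1$ kills $K(t_1,\dots,t_r)$, and hence
every element algebraic over $L'$.

Since $\overline N_1$ is an algebraic closure of $\widehat L$, some
$L$-embedding $M\to\overline N_1$ induces the given valuation on $M$.
Let $N$ be generated by $N_1$, $M$ and the $p$-th roots of unity. By
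\eqref{e:comp}, the $N_1$-algebra $N$ is generated by these roots of
unity and the image of $B$, all of which are algebraic over $L'$. So
$N/N_1$ has a basis $\{b_j\}$ with $\del b_j=0$. The lattice
$\bigoplus_jO_{N_1}b_j$ is preserved by $\del$, and (2) follows from
Lemma~\ref{l:key}.
\end{proof}

\section{Kodaira--Spencer classes at level \texorpdfstring{$p$}{p}}
\label{s:ks}

In \S\ref{s:dlog} and \S\ref{s:div}, $N$ is a discretely valued field
containing the $p$-th roots of unity, and $\mc A$ is an abelian scheme
over $O_N$. We assume that all $p$-torsion points of its generic fibre
$A$ are $N$-rational. Let $\g$ be the free $O_N$-module of invariant
vector fields on $\mc A$, so that the relative tangent sheaf is
$T=\mc O_{\mc A}\otimes\g$.

\subsection{Logarithmic derivatives}\label{s:dlog}

Let $Q$ be the function field of $A$, and let $O_Q$ be the local ring
of $\mc A$ at the generic point of its special fibre. Write
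$\phi=[p]^*:Q\to Q$. The morphism $[p]$ is finite and this generic
point is its own only preimage, so $O_Q$ is finite over $\phi(O_Q)$.

The extension $Q/\phi(Q)$ is Galois with group $A[p](N)$. By Kummer
theory it has a basis $\{y_\chi\}$, indexed by the characters of this
group, such that
\[
 y_\chi^p=\phi(g_\chi),\qquad g_\chi\in Q^\times.
\]
After scaling by elements of $N$, we may assume that $y_\chi$ and
$g_\chi$ are units of $O_Q$.

Fix $\chi$. Since $[p]$ is \'etale and surjective on $A$, the divisor
of $g_\chi$ on the regular scheme $\mc A$ is divisible by $p$. So we
can cover $\mc A$ by affine open sets $U_i$, each meeting the special
fibre, and write
\[
 g_\chi=u_if_i^p,\qquad u_i\in\mc O(U_i)^\times,\quad f_i\in O_Q^\times.
\]
On $U_i\cap U_j$ the ratio $u_i/u_j$ is the $p$-th power of a unit.
Therefore
\begin{equation}\label{e:glue}
 \frac{\theta u_i}{u_i}\equiv\frac{\theta u_j}{u_j}\pmod p
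 \quad\text{for every derivation $\theta$ of $\mc O(U_i\cap U_j)$.}
\end{equation}
In particular, for $\xi\in\g$ the functions $\xi u_i/u_i$ glue to an
element $\omega_\chi(\xi)$ of $H^0(\mc A,\mc O_{\mc A}/p)=O_N/p$. This
defines a linear map $\omega_\chi:\g\to O_N/p$, and
\begin{equation}\label{e:omega}
 \xi g_\chi/g_\chi\equiv\omega_\chi(\xi)\pmod{pO_Q}.
\end{equation}

\begin{lem}\label{l:ht}
If $\xi\in\g$ and $\omega_\chi(\xi)=0$ for all $\chi$, then
$v(\xi)>1-\ve$.
\end{lem}

\begin{proof}
Consider the derivation $\del=\xi/p$ of $Q$. The differential of $[p]$
is multiplication by $p$, so $\del\phi(h)=\phi(\xi h)$ for $h\in Q$.
Thus $\del$ preserves $\phi(O_Q)$. Differentiating
$y_\chi^p=\phi(g_\chi)$ and using \eqref{e:omega}, we get
\[
 \del y_\chi=\phi\Bigl(\frac{\xi g_\chi}{p\,g_\chi}\Bigr)\,y_\chi
 \in\phi(O_Q)\,y_\chi.
\]
So $\del$ preserves the lattice $\bigoplus_\chi\phi(O_Q)y_\chi$, and
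Lemma~\ref{l:key} gives $v(\xi f)>1-\ve$ for all $f\in O_Q$. An element
of $\g$ of valuation $0$ induces a nonzero derivation of the residue
field of $O_Q$. Hence $v(\xi f)=v(\xi)$ for some $f\in O_Q$.
\end{proof}

\subsection{Divisibility of Kodaira--Spencer classes}\label{s:div}

Let $D$ be a derivation of $O_N$ and let $\{U_i\}$ be an affine open
cover of $\mc A$. By smoothness, $D$ extends to a derivation $D_i$ of
each $\mc O(U_i)$. The \emph{Kodaira--Spencer class}
\[
 \kappa(D)\in H^1(\mc A,T)=H^1(\mc A,\mc O_{\mc A})\otimes\g
\]
is the class of the cocycle $(D_i-D_j)$; it does not depend on the
choices. Recall that $H^1(\mc A,\mc O_{\mc A})$ is a finite free
$O_N$-module.

\begin{lem}\label{l:hor}
For every $\chi$, we have $(1\otimes\omega_\chi)(\kappa(D))=0$ in
$H^1(\mc A,\mc O_{\mc A})/p$. Consequently $v(\kappa(D))>1-\ve$.
\end{lem}

\begin{proof}
Use the cover and the units $u_i$ attached to $\chi$ above. On $U_i$,
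the map $1\otimes\omega_\chi:T\to\mc O_{\mc A}/p$ is
$\theta\mapsto\theta u_i/u_i$. By \eqref{e:glue}, it sends $D_i-D_j$ to
\[
 \frac{D_iu_i}{u_i}-\frac{D_ju_i}{u_i}\equiv
 \frac{D_iu_i}{u_i}-\frac{D_ju_j}{u_j}\pmod p,
\]
which is a coboundary. Since $H^1(\mc A,\mc O_{\mc A})/p$ injects into
$H^1(\mc A,\mc O_{\mc A}/p)$, the first assertion follows.

Now write $\kappa(D)=\sum_l e_l\otimes\xi_l$, where $\{e_l\}$ is a
basis of $H^1(\mc A,\mc O_{\mc A})$. We have shown that
$\omega_\chi(\xi_l)=0$ for all $\chi$ and $l$, so $v(\xi_l)>1-\ve$ by
Lemma~\ref{l:ht}.
\end{proof}

\subsection{A criterion for incompressibility}

An abelian scheme $q:\mc A\to\mc Y$ over a smooth $R$-scheme has a
Kodaira--Spencer map $\KS:T_{\mc Y/R}\to R^1q_*T_{\mc A/\mc Y}$,
defined by the same cocycles. It is a map of vector bundles, and its
target commutes with base change. At a geometric point, it sends a
tangent vector to the class of the corresponding first order
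deformation of the fibre of $\mc A$.

\begin{prop}\label{p:crit}
Let $p$ be odd, let $\mc Y$ be an integral smooth $R$-scheme with
generic fibre $Y$, and let $\mc A\to\mc Y$ be an abelian scheme. Assume
that the fibre of $\KS$ at some generic point $\eta$ of the special
fibre is injective. Let $X\to Y$ be a dominant generically finite
morphism, with $X$ integral, such that $\mc A[p]$ becomes constant over
$K(X)$. Then $X\to Y$ is $p$-incompressible.
\end{prop}

\begin{proof}
Suppose not, and apply Proposition~\ref{p:der} to $M=K(X)$ to obtain
$N$ and $\del$. As $v$ is discrete on $N$, the minimum of $v(\del f)$
for $f\in O_N$ is attained. It equals $-v(\lambda)$ for some
$\lambda\in O_N$ with $v(\lambda)<\ve$. Then $D=\lambda\del$ is a
derivation of $O_N$.

By Proposition~\ref{p:der}(1), $\theta=\del|_{O_L}$ is an element of
valuation $0$ of
\[
 \Der_R(O_L,O_N)=T_{\mc Y/R,\eta}\otimes_{O_L}O_N.
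\]
The hypothesis on $\KS$ therefore gives $v(\KS(\theta))=0$. For the
abelian scheme $\mc A_{O_N}$ we have $\kappa(D)=\lambda\KS(\theta)$.
Indeed, let $U_i\subset\mc A_{O_L}$ be an affine open set and let
$\theta_i:\mc O(U_i)\to\mc O(U_i)\otimes_{O_L}O_N$ be a derivation
extending $\theta$. Then
$D_i(s\otimes b)=\lambda b\,\theta_i(s)+s\otimes Db$ extends $D$, and
$D_i-D_j=\lambda(\theta_i-\theta_j)$.

Since $N\supset K(X)$, Lemma~\ref{l:hor} applies to $\mc A_{O_N}$ and
gives
\[
 1-\ve<v(\kappa(D))=v(\lambda)<\ve.
\]
This is impossible, because $\ve\le1/2$ for odd $p$.
\end{proof}

\section{Shimura varieties}\label{s:shim}

We work in the setting of \cite[\S4.1]{FS}, which is that of Kottwitz
\cite[\S5]{Kot}. Fix a PEL datum of type A or C that is unramified at
$p$, with group $\mathsf G$, reflex field $E$ and self-dual
$\Z_p$-lattice $V_p$. Let $C_p=\mathsf G(\Z_p)$ be the hyperspecial
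subgroup stabilizing $V_p$, let $C_p'$ be the kernel of
$\mathsf G(\Z_p)\to\mathsf G(\F_p)$, and let
$C^p\subset\mathsf G(\mathbb A_f^p)$ be a sufficiently small compact
open subgroup. We write $S$ and $S(p)$ for the Shimura varieties over
$E$ of levels $C_pC^p$ and $C_p'C^p$.

We use the following result of \cite[\S5, \S8]{Kot}. Consider abelian
schemes up to prime-to-$p$ isogeny, with the prescribed endomorphisms
(subject to the determinant condition), a prime-to-$p$ polarization and
a level $C^p$ structure. They have a smooth quasi-projective fine
moduli scheme $\mc S$ over $O_E\otimes\Z_{(p)}$, where $O_E$ is the
ring of integers of $E$, and $S$ is open and closed in $\mc S_E$. Let
$\mc A\to\mc S$ be an abelian scheme representing the universal object.
The three properties below are standard.

\begin{lem}\label{l:pel}\leavevmode
\begin{enumerate}
\item The pullback of $\mc A[p]$ to $S(p)$ is constant.
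\item The Kodaira--Spencer map of $\mc A$ is injective at every
geometric point of $\mc S$.
\item Let $R$ be a dvr of residue characteristic $p$ whose fraction
field $K$ contains $E$. Then the closure in $\mc S_R$ of each
irreducible component of $S_K$ meets the special fibre.
\end{enumerate}
\end{lem}

\begin{proof}
On $S$, the local system $\mc A[p]$ is the one attached to the
representation $V_p/pV_p$ of $C_p$. The subgroup $C_p'$ acts trivially
on it, which gives (1).

A tangent vector at a geometric point $s$ is a first order deformation
of $\mc A_s$ with its extra structures. If its Kodaira--Spencer class
vanishes, the underlying deformation of schemes is trivial. After a
translation the trivialization respects zero sections, so it is an
isomorphism of abelian schemes. By rigidity, homomorphisms of abelian
schemes over an Artin local ring are determined by their reductions.
Hence the endomorphisms and the polarization are constant. So is the
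level structure, since prime-to-$p$ torsion is \'etale. The tangent
vector is therefore zero, which proves (2).

Special points are Zariski dense in a Shimura variety
\cite[\S13]{Mil}. So a given component of $S_K$ has a point, over a
finite extension $K'$ of $K$, whose abelian variety has complex
multiplication. Such an abelian variety has potentially good reduction
\cite[Theorem 6]{ST}. After enlarging $K'$, it thus extends to an
abelian scheme over a dvr $R'$ that dominates $R$ and has fraction
field $K'$. The endomorphisms and the polarization extend by the
N\'eron property. The level structure extends because prime-to-$p$
torsion is finite \'etale, and the determinant condition can be checked
over $K'$. The point therefore extends to $\mc S(R')$, which proves
(3).
\end{proof}

\section{Incompressibility of congruence covers}\label{s:ed}

We keep the notation of \S\ref{s:shim}.

\begin{thm}\label{t:main}
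Let $p$ be odd and let $K_0$ be any field containing $E$. Let $S'$ be
an irreducible component of $S_{K_0}$, and let $S(p)'$ be an
irreducible component of $S(p)_{K_0}$ lying over $S'$. Then
$S(p)'\to S'$ is $p$-incompressible.
\end{thm}

\begin{proof}
Suppose not. The two components and the data \eqref{e:comp} are defined
over a subfield $K\subset K_0$ that is finitely generated over $E$, so
we may assume $K_0=K$. Choose a discrete valuation of $K$ with residue
characteristic $p$: take the $p$-adic Gauss valuation for a
transcendence basis of $K/\Q$ and extend it to $K$. Its ring $R$
contains $O_E\otimes\Z_{(p)}$.

The scheme $\mc S_R$ is smooth over $R$, hence regular. So the closure
$\mc Y$ of $S'$ is a connected component of $\mc S_R$, and it is
integral and smooth over $R$. Its special fibre is nonempty by
Lemma~\ref{l:pel}(3). By parts (1) and (2) of that lemma,
Proposition~\ref{p:crit} applies to $\mc A|_{\mc Y}$ and $X=S(p)'$.
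This is a contradiction.
\end{proof}

\begin{ex}
Let $\mathsf G$ be the unitary similitude group attached to a Hermitian
form over a CM field $F$, or to a central division algebra over $F$
with an involution of the second kind. These data are of type A, so
Theorem~\ref{t:main} contains \cite[Theorem 5.1]{FS}. The further
assumptions made there, on the parity of the rank, on the signatures
and on the splitting of $p$, can all be dropped.
\end{ex}

\begin{rem}
The assumption $p\neq2$ enters only in the last line of the proof of
Proposition~\ref{p:crit}. For $p=3$ the two bounds $\ve$ and $1-\ve$
coincide, so the strict inequality in Lemma~\ref{l:key} is needed.
\end{rem}

\section{Abelian varieties}\label{s:ab}

For the map $[p]$, the order of the pole can be read off from the
differential, and \S\ref{s:ks} is not needed.

\begin{proof}[Proof of Theorem~\ref{t:ab}]
Suppose that data \eqref{e:comp} exist for $[p]:A\to A$. As in
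\S\ref{s:ed}, we may assume that the ground field $K$ is finitely
generated, and so is the fraction field of a dvr $R$ of residue
characteristic $p$. Such data still exist over any finite extension
$K'$ of $K$: replace $L_1$ by a factor of $L_1\otimes_KK'$ of degree
prime to $p$ over $L\otimes_KK'$. By the semistable reduction theorem
\cite[\S7.4, Theorem 1]{BLR}, we may therefore assume that $A$ extends
to a smooth $R$-group scheme $\mc A$ whose special fibre is a
semiabelian variety.

Let $Q=K(A)$, let $O_Q$ be the local ring of $\mc A$ at the generic
point of the special fibre, and let $\phi=[p]^*$. Since $[p]$ is an
isogeny of the special fibre, $O_Q$ dominates $\phi(O_Q)$. Apply
Proposition~\ref{p:der} with $O_L=\phi(O_Q)$ and $O_M=O_Q$ to obtain
$N$ and $\del$.

Let $\xi_1,\dots,\xi_n$ be a basis of the invariant vector fields on
$\mc A$. The $K$-derivation $\del|_Q:Q\to N$ equals $\sum_ic_i\xi_i$
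for some $c_i\in N$. Choose $z_1,\dots,z_n\in O_Q$ whose differentials
form a basis of $\Omega_{O_Q/R}$. The matrix $(\xi_iz_j)$ is invertible
over $O_Q$, so each $c_i$ is an $O_Q$-linear combination of the
$\del z_j$. By Proposition~\ref{p:der}(2), $v(c_i)>-\ve\ge-1$. Hence,
for every $h\in O_Q$, the element
\[
 \del\phi(h)=\sum_i p\,c_i\,\phi(\xi_ih)
\]
has positive valuation. This contradicts Proposition~\ref{p:der}(1).
\end{proof}

\begin{rem}
Theorem~\ref{t:ab} says that the essential dimension at $p$ of $[p]$ is
$\dim A$. It therefore also implies the lower bound of
\cite[Theorem 6.4]{FS} and its corollaries.
\end{rem}

\end{document}
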